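\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\e{\epsilon}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\R{\mathbb R}
\def\X{\mathcal X}
\def\1{\mathbf 1}
\def\rb{\bar\rho}

\begin{document}
\title{Large deviations principle for the invariant measures of boundary driven stochastic conservation laws with vanishing viscosity and noise correlation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a scalar conservation law on an interval, in contact with two reservoirs and perturbed by viscosity and conservative noise. The flux is any uniformly convex function of exclusion type, and the mobility is unrelated to it. We let the viscosity, the strength of the noise and its correlation length vanish together, and prove that the invariant measures satisfy a large deviations principle with an explicit nonlocal rate function. The result covers the whole phase diagram, including the coexistence line. For the coefficients of the exclusion process, the rate function is the one found by Derrida, Lebowitz and Speer. No exact solvability is used.
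\end{abstract}

\section{Introduction}

This paper deals with the following stochastic conservation law on the interval $(0,1)$:
\begin{equation}\label{eq}
\begin{cases}
\partial_t u+\partial_x f(u)=\nu\,\partial_x^2u+\sqrt{2\e\nu}\;\partial_x\big(a_\e(u)\sqrt{Q_\e}\,\partial_t w\big),\\[4pt]
u(t,0)=\rho_0,\qquad u(t,1)=\rho_1 .
\end{cases}
\end{equation}
The unknown $u(t,x)\in[0,1]$ is a density, $f$ is a convex flux, $a_\e^2$ approximates a mobility $\sigma$, and $\rho_0,\rho_1$ are the densities of two reservoirs. The forcing $\partial_tw$ is a space-time white noise, which the operator $\sqrt{Q_\e}$ correlates over a length $\delta(\e)$. Our interest is in the invariant measures of \eqref{eq} when $\e$, $\delta(\e)$ and the viscosity $\nu(\e)$ all tend to zero.

Equation \eqref{eq} is the fluctuating hydrodynamics of a driven diffusive system. When $\rho_0\ne\rho_1$, its steady state is in general not known, and the rate function plays the role of a nonequilibrium free energy. For the open asymmetric exclusion process, Derrida, Lebowitz and Speer \cite{DLS} computed this function by the matrix ansatz and found that it is nonlocal. Later derivations and extensions \cite{ED,BZ,HY} also rest on exact descriptions of the steady state.

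A dynamical approach should need no such description. Jensen and Varadhan \cite{J,V} identified the cost of a path with its entropy production (see also \cite{QT}). Mariani \cite{M} obtained the corresponding upper bound, and a partial lower bound, for equations like \eqref{eq} on the torus, building on \cite{BBMN}. On the torus the quasi-potential is the relative entropy \cite{BCM}. With reservoirs, a boundary cost was proposed in \cite{BD}. Bahadoran \cite{Ba}, in the work closest to ours, computed a quasi-potential for the resulting inviscid action and obtained a generalization of the functional of \cite{DLS}. That result is variational and does not concern the invariant measure of a stochastic dynamics. The viscous quasi-potential and its inviscid limit were studied in \cite{BGL,BDGJL} for the solvable coefficients of the exclusion process. As far as we know, an inviscid large deviations principle for an open steady state has not been proved outside the solvable models.

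Our goal is to prove such a principle for general $f$ and $\sigma$, with an explicit rate function. We take the strategy from Cerrai and Paskal \cite{CP}, who treated the invariant measures of the 2D Navier--Stokes equations. There the correlation length vanishes together with the noise, but slowly enough for the noise to be negligible in the relevant estimates. Path bounds that are uniform in the initial condition then follow from the stability of the deterministic flow. They are transferred to the invariant measures as in \cite{S} (see also \cite{BG}). The rate function is explicit because the nonlinearity drops out of the balance of one functional, the enstrophy.

Two new difficulties arise here. First, the stability estimate must survive the inviscid limit. We obtain it for the primitive of $u$, in the supremum norm. Second, the nonlinearity drops out of the entropy balance only up to boundary terms. We compensate these terms with maxima of the tilted primitive, which are the source of the nonlocality. Optimal paths are built by front tracking backward in time, so a dynamical lower bound is needed only along piecewise constant paths.

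\section{Preliminaries}

We assume that $\rho_0,\rho_1\in(0,1)$ and
\[
f\in C^3([0,1]),\quad f''>0,\quad f(0)=f(1);\qquad
\sigma\in C^1([0,1]),\quad \sigma>0\text{ on }(0,1),\quad\sigma(0)=\sigma(1)=0 .
\]
Concave fluxes are covered by the reflection $x\mapsto1-x$. We denote by $\rho_*$ the minimum point of $f$, and by $v\mapsto\hat v$ the decreasing involution of $[0,1]$ such that $f(\hat v)=f(v)$. We write $f[a,b]=(f(b)-f(a))/(b-a)$. The entropy $s$ is defined by $s''=1/\sigma$, so that $s'$ maps $(0,1)$ onto $\R$. We set
\[
s(r|\rho)=\int_\rho^r(r-v)s''(v)\,dv,\qquad S_\rho(u)=\int_0^1s(u(x)|\rho)\,dx .
\]

The state space $U$ consists of the measurable functions $u:(0,1)\to[0,1]$, with the distance
\[
d(u,\tilde u)=\max_{y,z}\Big|\int_y^z(u-\tilde u)\,dx\Big| .
\]
This distance induces the weak topology, and $U$ is compact. Open balls are denoted by $B(u,\eta)$.

Let $w$ be a cylindrical Wiener process in $L^2(0,1)$, and let $A$ be minus the Neumann Laplacian, with eigenbasis $\{e_k\}$. We take
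\[
Q_\e=(I+\delta^4A^2)^{-1},\qquad a_\e=\frac{\sigma}{\sqrt{\sigma+\delta}},
\]
where $\delta=\delta(\e)$ and $\nu=\nu(\e)$ satisfy
\begin{equation}\label{scal}
\lim_{\e\to0}\nu=0,\qquad\lim_{\e\to0}\frac\delta\nu=0,\qquad\lim_{\e\to0}\e\,\nu\,\delta^{-3}=0 .
\end{equation}
In particular $\e\delta^{-2}\to0$. An example is $\nu=\e^{1/5}$, $\delta=\e^{1/3}$. We have $a_\e^2\le\sigma$, $|a_\e-\sqrt\sigma|\le\sqrt\delta$ and $|a_\e'|\le C\delta^{-1/2}$. If $q_k\le1$ are the eigenvalues of $Q_\e$, then
\begin{equation}\label{Q}
\sum_kq_k\|e_k\|_\infty^2\le\frac C\delta,\qquad\sum_kq_k\|e_k'\|_\infty^2\le\frac C{\delta^3},\qquad\|(I-\sqrt{Q_\e})g\|_{L^2}\le\delta\|g'\|_{L^2}.
\end{equation}
Hence the It\^o correction associated with \eqref{eq} satisfies
\begin{equation}\label{trace}
\mathcal T_\e:=\e\nu\sum_kq_k\big|\partial_x(a_\e(u)e_k)\big|^2\le C\e\delta^{-2}\,\nu u_x^2+C\e\nu\delta^{-3}.
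\end{equation}

We solve \eqref{eq} through the height $h$, with $u=h_x$:
\begin{equation}\label{height}
dh=[\nu h_{xx}-f(h_x)]\,dt+\sqrt{2\e\nu}\,a_\e(h_x)\sqrt{Q_\e}\,dw,\qquad h_x(t,0)=\rho_0,\quad h_x(t,1)=\rho_1 .
\end{equation}
Extend $f$ to a Lipschitz function on $\R$, and extend $\sigma$ by zero. Since $\e\delta^{-2}\to0$, for small $\e$ equation \eqref{height} is weakly monotone and coercive in the triple $H^1\subset L^2\subset(H^1)'$. It thus has a unique strong solution, which depends continuously on $h(0)\in L^2$ \cite[Chapter 4]{LR}. Subtract a quadratic function carrying the boundary data, and use Galerkin approximations in the basis $\{e_k\}$. Then \eqref{trace} gives $u\in L^2(\Omega\times(0,T);H^1)$ whenever $u(0)\in U$. It\^o's formula for a convex entropy vanishing on $[0,1]$ shows that $u(t)\in U$. (For this form of It\^o's formula, see \cite[Appendix A]{DHV}.)

We write $u_\e^\zeta$ for the solution starting from $\zeta\in U$. It is a Feller process on a compact space, so it has invariant measures. From now on $\mu_\e$ denotes any one of them.

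We now describe the rate function. For $k\in[0,1]$, let
\[
L_k(u)=\max_{y\in[0,1]}\int_0^y(u-k)\,dx,\qquad R_k(u)=\max_{y\in[0,1]}\int_y^1(k-u)\,dx .
\]
These functions are $1$-Lipschitz in $u$ and in $k$. As $k$ grows, $L_k$ decreases and $R_k$ increases. If $h_x=u$ and $M_k=\max_x(h(x)-kx)$, then
\begin{equation}\label{LR}
L_k(u)=M_k-h(0),\qquad R_k(u)=M_k-h(1)+k .
\end{equation}

When $\rho_0\le\rho_1$, let $\rb$ be the minimum point of $f$ in $[\rho_0,\rho_1]$, and define
\begin{equation}\label{fan}
V(u)=S_{\rb}(u)+\int_{\rho_0}^{\rb}L_{\hat v}(u)\,s''(v)\,dv+\int_{\rb}^{\rho_1}R_{\hat v}(u)\,s''(v)\,dv .
\end{equation}

When $\rho_0>\rho_1$, let $K=(\rho_1,\rho_0)$ and $\Lambda=\int_Ks''$. Denote by $\langle\cdot\rangle_J$ the average over an interval $J$ with respect to $s''(v)\,dv$. The intervals with $\int_Js''=\Lambda$ are the images under $(s')^{-1}$ of $(\lambda,\lambda+\Lambda)$, $\lambda\in\R$. The derivative of $\langle f\rangle_J$ in $\lambda$ has the sign of the slope of the chord of $f$ over $J$. So $\langle f\rangle_J$ first decreases and then increases, strictly, and it tends to $f(0)=f(1)$ at both ends. Therefore, if $f(\rho_0)\neq f(\rho_1)$, there is exactly one interval $K'\ne K$ with
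\[
\int_{K'}s''=\Lambda,\qquad\langle f\rangle_{K'}=\langle f\rangle_K=:\bar f .
\]
If $f(\rho_0)=f(\rho_1)$, we put $K'=K$. Let $\bar v=\langle v\rangle_{K'}$ and $\kappa=\Lambda(\langle v\rangle_K-\bar v)$, and note that $\kappa$ has the sign of $f(\rho_0)-f(\rho_1)$. We define
\begin{equation}\label{shock}
V(u)=\min_{y\in[0,1]}\Big\{\int_0^ys(u|\rho_0)\,dx+\int_y^1s(u|\rho_1)\,dx+\kappa^+(1-y)+\kappa^-y\Big\}.
\end{equation}

\begin{definition}
Let $V:U\to[0,\infty]$ have compact level sets. The family $\{\mu_\e\}$ satisfies a large deviations principle with rate function $V$ if, for all open $\mathcal O\subset U$ and closed $\mathcal F\subset U$,
\[
\liminf_{\e\to0}\e\log\mu_\e(\mathcal O)\ge-\inf_{\mathcal O}V,\qquad\limsup_{\e\to0}\e\log\mu_\e(\mathcal F)\le-\inf_{\mathcal F}V .
\]
\end{definition}

We can now state our main result.

\begin{theorem}\label{main}
Assume \eqref{scal}. For all $\rho_0,\rho_1\in(0,1)$, the invariant measures $\{\mu_\e\}$ of equation \eqref{eq} satisfy a large deviations principle in $U$. The rate function is given by \eqref{fan} if $\rho_0\le\rho_1$, and by \eqref{shock} if $\rho_0>\rho_1$.
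\end{theorem}

\begin{remark}
Let $\sigma(v)=-f(v)=v(1-v)$. Then $\hat v=1-v$, $K'=1-K$ and $\kappa=\log(\sigma(\rho_1)/\sigma(\rho_0))$. Moreover, \eqref{fan} is the supremum of $\int_0^1[s(u|F)+\log(\sigma(F)/\sigma(\rb))]\,dx$ over nondecreasing $F$ with values in $[\rho_0,\rho_1]$. Up to the reflection $x\mapsto1-x$, these are the two formulas of \cite{DLS}. We assume no symmetry between $f$ and $s$, and in general $K'$ is not the image of $K$ under $v\mapsto\hat v$. On the other hand, the theorem does not cover nonconvex fluxes, nor the regime $\e\sim\nu\sim\delta$ of a lattice gas.
\end{remark}

The transformation $u\mapsto1-u(t,1-x)$ preserves our class of equations and the definition of $V$. Hence we may assume that one of the following cases holds.
\begin{itemize}
\item[(A)] $\rho_0\le\rho_*\le\rho_1$, so that $\rb=\rho_*$.
\item[(B)] $\rho_*<\rho_0\le\rho_1$, so that $\rb=\rho_0$.
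\item[(C)] $\rho_0>\rho_1$ and $f(\rho_0)\ge f(\rho_1)$. We then set $\rb=\rho_0$, and we have $\rho_0>\rho_*$ and $\hat\rho_0\le\rho_1$.
\end{itemize}
In case (C), the identity $s(r|\rho_0)-s(r|\rho_1)=\Lambda(\langle v\rangle_K-r)$ turns \eqref{shock} into
\begin{equation}\label{shock2}
V(u)=S_{\rb}(u)-\Lambda R_{\bar v}(u).
\end{equation}
Thus $V-S_{\rb}$ is always continuous, and $V$ is lower semicontinuous. It vanishes only at the constant $\rb$, except on the \emph{coexistence line} $\rho_0>\rho_1$, $f(\rho_0)=f(\rho_1)$. There it vanishes exactly at the profiles $p_y=\rho_0\1_{(0,y)}+\rho_1\1_{(y,1)}$, $y\in[0,1]$.

\section{Large deviation bounds for the paths}

\subsection{The action functional}

Let $\X_T$ be the space $C([0,T];U)$ with the distance $\sup_td(u(t),\tilde u(t))+\|u-\tilde u\|_{L^1((0,T)\times(0,1))}$. We call $u\in\X_T$ a \emph{weak solution} if $u_t+f(u)_x=0$ in the sense of distributions. It then has a Lipschitz height $h$, with $h_x=u$ and $h_t=-f(u)$.

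Let $\chi(x,v)=(1-x)\1_{\rho_0>v}+x\1_{\rho_1>v}$. For $u\in\X_T$ and $\theta\in C_c^\infty((0,T)\times[0,1]\times(0,1))$, we define
\begin{equation}\label{m}
\begin{split}
\langle m_u,\theta\rangle={}&-\iiint\1_{u>v}\big[(u-v)\theta_t+(f(u)-f(v))\theta_x\big]\,dt\,dx\,dv\\
&+\iiint\big[(u-v)(\chi\theta)_t+(f(u)-f(v))(\chi\theta)_x\big]\,dt\,dx\,dv .
\end{split}
\end{equation}
This quantity is continuous in $u$. For a weak solution the second line is a boundary term, and in the interior $m_u$ is the production of the entropy $(u-v)^+$. The action is
\[
I_T(u)=\sup\{\langle m_u,\theta\rangle:\ 0\le\theta(t,x,v)\le s''(v)\}
\]
if $u$ is a weak solution, and $I_T(u)=\infty$ otherwise. It is lower semicontinuous. When it is finite, $m_u$ is a Radon measure and $I_T(u)=\int s''\,dm_u^+$. Testing with products of cut-off functions of $t$ and $v$, we find that the total variation of $m_u$ is at most $C(1+T+I_T(u))$.

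We shall use the following known results.

\begin{theorem}[Murat and Tartar, see \cite{Da2}]\label{MT}
Let $u_n$ take values in $[0,1]$. For $\eta(v)=v$ and for $\eta=f$, let $q'=\eta'f'$, and suppose that $\partial_t\eta(u_n)+\partial_xq(u_n)$ is the sum of a sequence precompact in $H^{-1}_{\rm loc}$ and a bounded sequence of measures. Then $\{u_n\}$ is precompact in $L^1$.
\end{theorem}

Since weak solutions are uniformly Lipschitz in time with values in $U$, it follows that $I_T$ has compact level sets.

\begin{theorem}\label{struct}
Let $u$ be a weak solution such that $m_u$ is a finite measure.
\begin{itemize}
\item[(i)] (De Lellis, Otto and Westdickenberg \cite{DOW}.) There is a $1$-rectifiable set $\mathcal J\subset(0,T)\times(0,1)$ outside which $u$ has vanishing mean oscillation. At $\mathcal H^1$-a.e.\ point of $\mathcal J$, the blow-ups of $u$ converge in $L^1_{\rm loc}$ to two constant states $u^-$ (left) and $u^+$ (right), separated by the tangent line. On $\mathcal J$, the measure $m_u$ is given by the jump formula \eqref{jump} below.
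\item[(ii)] (Vasseur \cite{Va}, and Panov \cite{P} for non-entropic solutions.) There are traces $u_0,u_1$ such that $\operatorname{ess\,lim}_{x\to i}\int_0^T|u(t,x)-u_i(t)|\,dt=0$ for $i=0,1$.
\end{itemize}
\end{theorem}

A front with states $u^\pm$ has velocity $c=f[u^-,u^+]$, and along it the height has derivative $\ell=cu^\pm-f(u^\pm)$. The jump formula reads
\begin{equation}\label{jump}
m_u=(\1_{u^+>v}-\1_{u^->v})\,\psi(v)\,dv\,dt,\qquad\psi(v)=cv-\ell-f(v),
\end{equation}
where, by the coarea formula, the contributions of the fronts present at time $t$ are added. The function $\psi$ is positive between $u^-$ and $u^+$, and negative outside.

We write $j_i=f(u_i)=-\frac d{dt}h(t,i)$ for the boundary currents. Concentrating $\theta$ at the boundary in \eqref{m}, we see that \eqref{jump} also gives the boundary part of $m_u$, provided we put $c=0$ and
\begin{equation}\label{bdry}
(u^-,u^+,\ell)=(\rho_0,u_0,-j_0)\ \text{ at }x=0,\qquad(u^-,u^+,\ell)=(u_1,\rho_1,-j_1)\ \text{ at }x=1 .
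\end{equation}
Thus $\psi=j_i-f$ at $x=i$.

\subsection{Uniform upper bound}

The next result is a version with reservoirs, uniform in the initial condition, of the upper bound in \cite{M}.

\begin{proposition}\label{pathup}
For every closed set $\mathcal C\subset\X_T$,
\[
\limsup_{\e\to0}\e\log\sup_{\zeta\in U}\P(u_\e^\zeta\in\mathcal C)\le-\inf_{\mathcal C}I_T .
\]
\end{proposition}

\begin{proof}
Fix $N>0$ and let $\Phi=N\1_{\mathcal C^c}$, which is lower semicontinuous. By the variational representation of \cite{BDM},
\[
-\e\log\E\,e^{-\Phi(u_\e^\zeta)/\e}=\inf_\phi\E\Big[\frac12\|\phi\|^2+\Phi(u)\Big].
\]
Here $\|\cdot\|$ is the space-time $L^2$ norm, $\phi$ ranges over adapted controls with $\|\phi\|$ bounded, and $u$ solves \eqref{eq} with the additional drift $\sqrt{2\nu}\,\partial_xb$, where $b=a_\e(u)\sqrt{Q_\e}\phi$. Take sequences $\e\to0$ and $\zeta_\e\in U$, and almost optimal controls, so that $\E\|\phi\|^2\le2N+2$. It is enough to prove that, along a subsequence,
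\begin{equation}\label{goal}
\liminf\Big[\frac12\|\phi\|^2+\Phi(u)\Big]\ge\inf_{\X_T}(I_T+\Phi),\qquad\P\text{-a.s.}
\end{equation}
Indeed, we then apply Fatou's lemma and let $N\to\infty$.

{\em Step 1.} We apply It\^o's formula to $\int_0^1|u-(1-x)\rho_0-x\rho_1|^2dx$. Since $\int_0^1f(u)u_x\,dx$ is a constant, \eqref{trace} gives
\begin{equation}\label{energy}
\nu\|u_x\|^2\le C(1+\|\phi\|^2)+Z,\qquad\E Z^2\le C\e\,(1+\nu\,\E\|u_x\|^2),
\end{equation}
where $Z$ is a stochastic integral. In particular, $\nu\,\E\|u_x\|^2\le C$.

Next, for $\eta\in C^2$ and $q'=\eta'f'$, we have
\begin{equation}\label{ent}
\partial_t\eta(u)+\partial_xq(u)=\partial_x\big[\eta'(u)(\nu u_x+\sqrt{2\nu}\,b)\big]-\eta''(u)u_x(\nu u_x+\sqrt{2\nu}\,b)+\eta''(u)\mathcal T_\e+\partial_tZ_\eta,
\end{equation}
with $Z_\eta(t)=\sqrt{2\e\nu}\int_0^t\eta'(u)\,\partial_x(a_\e(u)\sqrt{Q_\e}\,dw)$. By \eqref{trace} and \eqref{scal}, $\E\sup_t\|Z_\eta(t)\|_{L^2}^2\to0$.

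Finally, for a test function $\theta$, let $p(t,x,r)=\int\theta(t,x,v)(\1_{r>v}-\chi(x,v))\,dv$. This function vanishes at $(x,r)=(0,\rho_0)$ and at $(x,r)=(1,\rho_1)$. So no boundary terms arise in It\^o's formula for $\iint\theta\,(\1_{u>v}-\chi)(u-v)\,dv\,dx$, which gives
\begin{equation}\label{mito}
\langle m_u,\theta\rangle=-\iint(\theta u_x+p_x)(\nu u_x+\sqrt{2\nu}\,b)+\iint\theta\,\mathcal T_\e+Z_\theta,\qquad\E Z_\theta^2\le C_\theta\,\e .
\end{equation}
Here $\theta$ and the partial derivative $p_x$ are evaluated at $(t,x,u)$.

{\em Step 2.} Fix a countable $C^1$-dense set of test functions with $0\le\theta\le s''$. We pass to a subsequence along which $Z$, the two processes $Z_\eta$ needed in Theorem \ref{MT}, and all the $Z_\theta$ tend to zero almost surely. Fix a realization for which this happens and the lower limit in \eqref{goal} is finite, and take a further subsequence attaining it.

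By \eqref{energy}, $\nu\|u_x\|^2$ is bounded. On the right side of \eqref{ent}, the first and last terms tend to zero in $H^{-1}$, and the other two are bounded in $L^1$. So Theorem \ref{MT} gives precompactness in $L^1$. Equation \eqref{ent} with $\eta(v)=v$ gives asymptotic equicontinuity in $U$. Hence a subsequence converges in $\X_T$ to a weak solution $\tilde u$.

In \eqref{mito}, the terms containing $p_x$ or $\mathcal T_\e$ vanish in the limit. Moreover, since $\theta a_\e^2\le1$,
\[
-\theta u_x(\nu u_x+\sqrt{2\nu}\,b)\le\tfrac12\theta b^2\le\tfrac12|\sqrt{Q_\e}\phi|^2 .
\]
Thus $I_T(\tilde u)\le\liminf\frac12\|\phi\|^2$, and \eqref{goal} follows.
\end{proof}

\subsection{Uniform lower bound along polygonal paths}

A \emph{polygonal path} is a weak solution with values in $(0,1)$ which is constant on each cell of a finite partition of $[0,T]\times[0,1]$ into polygons. Its action is computed from \eqref{jump} and \eqref{bdry}.

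\begin{proposition}\label{pathlow}
Let $\tilde u$ be a polygonal path. For all $\eta,\gamma>0$,
\[
\liminf_{\e\to0}\ \e\log\inf_{d(\zeta,\tilde u(0))\le\eta}\P\big(d(u_\e^\zeta(T),\tilde u(T))\le\eta+\gamma\big)\ge-I_T(\tilde u).
\]
\end{proposition}

\begin{proof}
{\em Step 1.} Fix $\tau>0$, and test \eqref{height} against finitely many smooth probability densities, supported in subintervals of $(0,1)$ of length at most $\tau$. Since $h$ is $1$-Lipschitz in $x$, we get $d(u_\e^\zeta(\tau),\zeta)\le C\tau$ with probability tending to one, uniformly in $\zeta$. So short time intervals can be crossed at no cost and with small error. By the Markov property, we may therefore assume that on $[0,T]$ the fronts of $\tilde u$ touch neither each other nor the boundary.

{\em Step 2.} We replace each front by a viscous layer, as in \cite{BBMN}, and we do the same at the boundary, using \eqref{bdry}. Fix $\alpha>0$. For a front with $u^-\ne u^+$, let $\varsigma=\operatorname{sgn}(u^+-u^-)$ and let $W$ solve
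\[
W'=\varsigma\,(|\psi(W)|+\alpha),
\]
passing from $u^-$ to $u^+$ over a bounded interval. If the front is at $y(t)$, we replace $\tilde u$ near it by $W((x-y(t))/\nu)$. Boundary layers are placed so as to take the value $\rho_i$ at $x=i$. The resulting function has a primitive $g$ which differs from the height of $\tilde u$ by $O(\nu)$. It satisfies $g_t=\ell-cW$ in each layer and $g_t=-f(g_x)$ elsewhere.

Put $e=-2\varsigma(\varsigma\psi(W))^+/\sqrt{\sigma(W)}$ in the layers and $e=0$ elsewhere. Since $r+|r|=2r^+$, we have
\[
\big|g_t+f(g_x)-\nu g_{xx}-\sqrt{\sigma(g_x)}\,e\big|\le\alpha,\qquad g_x(t,0)=\rho_0,\quad g_x(t,1)=\rho_1 .
\]
Changing variables to $v=W$ in each layer, we find
\[
\frac{\|e\|^2}{4\nu}=T\sum_{\rm layers}\int\frac{((\varsigma\psi)^+)^2}{|\psi|+\alpha}\,s''\,dv\le I_T(\tilde u).
\]
The function $\psi(W)$ vanishes at every end of a layer that lies inside $(0,1)$. Hence $e$ is bounded and Lipschitz in $x$, with $\|e_x(t)\|_{L^2}\le C\nu^{-1/2}$.

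{\em Step 3.} Let $\tilde\P$ be the measure under which $\tilde w=w-(2\e\nu)^{-1/2}\int_0^te\,ds$ is a cylindrical Wiener process. Its entropy relative to $\P$ is at most $I_T(\tilde u)/\e$. The difference $z=h-g$ satisfies $|z_x|\le1$, $z_x=0$ at the boundary, and
\[
dz=(\nu z_{xx}+r_1+r_2)\,dt+\sqrt{2\e\nu}\,a_\e(u)\sqrt{Q_\e}\,d\tilde w,\qquad r_2=a_\e(u)(\sqrt{Q_\e}-I)e .
\]
Since $g_x$ stays in a compact subset of $(0,1)$, we have $|r_1|\le C|z_x|+\alpha+C\sqrt\delta$. By \eqref{Q}, $\|r_2\|_{L^2}\le C\delta\nu^{-1/2}$.

For fixed $\lambda\ge1$, set
\[
N=\frac\nu\lambda\log\int_0^1\exp(\lambda z/\nu)\,dx,\qquad\pi=\exp\big(\lambda(z-N)/\nu\big).
\]
Then $\pi$ is a probability density. As $z$ is $1$-Lipschitz, we have $\pi\le C\lambda/\nu$, and $|N-\max z|\to0$ uniformly as $\e\to0$. Using $\nu\int\pi z_{xx}=-\lambda\int\pi z_x^2$, It\^o's formula gives
\[
dN\le\Big[\int\pi\,(C|z_x|-\lambda z_x^2)\,dx+\alpha+C\sqrt\delta+C\sqrt\lambda\,\frac\delta\nu+C\lambda\frac\e\delta\Big]dt+dZ,
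\]
where $Z$ is a martingale with $\langle Z\rangle_T\le C\lambda\e T$. By \eqref{scal}, it follows that
\[
\max z(T)\le\max z(0)+(\alpha+C/\lambda)T+o(1)
\]
in $\tilde\P$-probability, uniformly in $\zeta$. The same holds for $-z$.

Now $d(u,g_x)$ is the oscillation of $z$. If $\alpha$ is small and $\lambda$ is large, the event $G$ in the statement therefore satisfies $\tilde\P(G)\to1$, uniformly in $\zeta$. We conclude by the entropy inequality
\[
\log\P(G)\ge-\frac{\operatorname{Ent}(\tilde\P|\P)+\log2}{\tilde\P(G)} .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{main}}

Both bounds rest on the entropy balance of a weak solution with finite action. We take $\theta$ independent of $x$ in \eqref{m} and use $\frac d{dt}\int u\,dx=j_0-j_1$. For a.e.\ $t_1<t_2$, this gives
\begin{equation}\label{bal}
S_{\rb}(u(t_2))-S_{\rb}(u(t_1))=\int s''\,dm_u^+-\int s''\,dm_u^-+\int_{t_1}^{t_2}(B_0+B_1)\,dt .
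\end{equation}
Here $m_u$ is restricted to times in $(t_1,t_2)$ and, with oriented integrals,
\[
B_0=\int_{\rho_0}^{\rb}(f(v)-j_0)\,s''(v)\,dv,\qquad B_1=\int_{\rb}^{\rho_1}(f(v)-j_1)\,s''(v)\,dv .
\]
Identity \eqref{bal} holds as written for polygonal paths. In general, it holds with $s''$ multiplied by a cut-off function compactly supported in $(0,1)$. We call $\int s''\,dm_u^-$ the \emph{dissipation}. In case (C), $B_0=0$ and $B_1=\Lambda(j_1-\bar f)$.

\subsection{Lower bound}

\begin{proposition}\label{low}
For all $u\in U$ and $\eta>0$, we have $\liminf_{\e\to0}\e\log\mu_\e(B(u,\eta))\ge-V(u)$.
\end{proposition}

The proof relies on the next lemma. The idea of reversing time with boundary data that depend on the profile appears in \cite{Ba}, and front tracking goes back to \cite{Da1}.

\begin{lemma}\label{path}
Let $\bar u\in U$ be piecewise constant with values in $(0,1)$, and let $\gamma>0$. Then there is a polygonal path from the constant $\rb$ to $\bar u$ with action at most $V(\bar u)+\gamma$.
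\end{lemma}

\begin{proof}
We construct the path in reversed time $\tau$, starting from $\bar u$. Thus $u=G_x$ with $G_\tau=f(G_x)$, and a front has velocity $-f[u^-,u^+]$. Action and dissipation always refer to the forward path.

Let $\Gamma$ be a finite grid, invariant under $v\mapsto\hat v$, containing $\rho_*,\rho_0,\rho_1$ and the values of $\bar u$. We assume that consecutive points are at distance at most $\mathfrak m$, and that $\Gamma$ lies in a compact subinterval of $(0,1)$ independent of $\mathfrak m$.

{\em Step 1. The scheme.} An increasing jump is propagated as a single front, called an \emph{ascent}. A decreasing jump is split into fronts between consecutive grid points, called \emph{steps}. We use boundary data $F_0\le\rho_*\le F_1$ in $\Gamma$, which will change finitely many times. We call the traces admissible if
\[
u_0=F_0\ \text{ or }\ u_0\ge\hat F_0,\qquad\qquad u_1=F_1\ \text{ or }\ u_1\le\hat F_1 .
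\]
When $u_1$ is not admissible, we emit the fronts joining $u_1$ to $F_1$. They all move to the left. We proceed symmetrically at $x=0$. In this way, $j_i\ge f(F_i)$ at all times.

Two neighboring steps move apart, and two neighboring fronts between the same pair of values are parallel. Hence, when two or more fronts meet, the outer states satisfy $u^-\le u^+$, and at most one ascent emerges. When fronts reach $x=1$, the new trace is at most $F_1$, since a step moving to the right has both states at most $\rho_*$. So at most one ascent is emitted. None is emitted if a single ascent has arrived. The situation at $x=0$ is symmetric. Thus, while the data are fixed, no step is created, and the number of fronts plus the number of steps decreases at every event. There are therefore finitely many events.

In all cases we shall eventually have $F_0=\rho_*$ and $F_1=\rb$. After the last event all fronts are at rest. No step is at rest, because $\rho_*\in\Gamma$. An ascent at rest has $u^-<\rho_*$, and this is excluded by $u_0\ge\rho_*$. So $u$ is a constant, at least $\rho_*$ and admissible at $x=1$. That is, $u=\rb$. We stop at such a time $T$.

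A step of size $r$ has speed at least $r/C$ and dissipates at rate at most $Cr^3$. So it dissipates at most $Cr^2$ during its life. Steps are created only at $\tau=0$ and when the data change, and their total size will be bounded independently of $\mathfrak m$. Ascents do not dissipate. By \eqref{bal}, the action is therefore at most
\begin{equation}\label{cost}
S_{\rb}(\bar u)+C\mathfrak m+\int_0^T\big(D_0-B_0+D_1-B_1+D_*\big)\,d\tau .
\end{equation}
Here $D_i$ is the dissipation rate at $x=i$, and $D_*$ is that of one additional front used in Step 3. In cases (B) and (C) we take $F_0\equiv\rho_*$. Then $u_0$ and $\rho_0$ both lie where $f$ increases, and \eqref{jump} gives $D_0=B_0=0$.

Finally, let $k\in\Gamma$ and $M_k(\tau)=\max_x(G(\tau,x)-kx)$. At an interior maximum point we have $u^-\ge k\ge u^+$. Unless the point lies on the additional front, one of these two states equals $k$. Hence, for a.e.\ $\tau$,
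\begin{equation}\label{Mk}
M_k'=\begin{cases}
f(k)&\text{if there is an interior maximum point off the additional front},\\
j_0&\text{if $0$ is a maximum point, in which case }u_0\le k,\\
j_1&\text{if $1$ is a maximum point, in which case }u_1\ge k .
\end{cases}
\end{equation}

{\em Step 2. Cases (A) and (B).} For $v\in\Gamma\cap[\rb,\rho_1]$, let $\tau_v$ be the first time at which $R_{\hat v}(u(\tau))=0$. It is nonincreasing in $v$. We let $F_1(\tau)$ be the smallest such $v$ with $\tau_v\le\tau$, and $F_1(\tau)=\rho_1$ if there is none. In case (A) we define $F_0$ symmetrically: it is the largest $v\in\Gamma\cap[\rho_0,\rho_*]$ for which $L_{\hat v}$ has already vanished, and $\rho_0$ if there is none. Both data are monotone in time, so their changes create steps of total size at most $1$.

We claim that, for $v\in\Gamma\cap[\rb,\rho_1]$ and a.e.\ $\tau$,
\begin{equation}\label{Rdot}
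\frac d{d\tau}R_{\hat v}=f(v)-j_1\qquad\text{whenever }R_{\hat v}>0 .
\end{equation}
By \eqref{LR} and \eqref{Mk}, we only have to consider a maximum point at $0$, for $k=\hat v\le\rho_*$. Then $L_k=0$, so $L_{\rho_*}=0$ and $F_0=\rho_*$. Admissibility gives $\rho_*\le u_0\le k$. Hence $j_0=f(k)=f(v)$, which proves \eqref{Rdot}.

Before $\tau_v$ we have $F_1\ge v$, and so $j_1\ge f(v)$. If $v<\rho_1$, then in fact $F_1>v$, and \eqref{Rdot} shows that $\tau_v<\infty$. In particular $F_1$ reaches $\rb$. After $\tau_v$ we have $F_1=v'$ for some $v'\le v$. As long as $F_1=v'$, equation \eqref{Rdot} prevents $R_{\hat v'}$ from becoming positive again. Therefore $u_1\ge\hat v'$, and admissibility gives $j_1=f(v')\le f(v)$. Integrating \eqref{Rdot}, we obtain
\[
\int_0^T(j_1-f(v))^+\,d\tau\le R_{\hat v}(\bar u).
\]
The left side is nonincreasing in $v$. So the same bound holds for every $v\in[\rb,\rho_1]$, with an additional error $\mathfrak m$.

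Since $u_1\le\rho_1$, the density of $m_u$ at $x=1$ is $\1_{u_1<v<\rho_1}(j_1-f(v))$. It is nonnegative for $v\le\rb$, because $j_1=f(u_1)\ge f(\rb)$ and $f$ is convex. Thus
\[
D_1-B_1\le\int_{\rb}^{\rho_1}(j_1-f(v))^+s''(v)\,dv .
\]
In case (A), the same arguments apply at $x=0$, with $L_{\hat v}$ in place of $R_{\hat v}$. Hence \eqref{cost} is at most $V(\bar u)+C\mathfrak m$.

{\em Step 3. Case (C).} Choose an interval $J=(b_1,b_0)$ with $\int_Js''=\Lambda$, slightly to the left of $K'$. Then $f[b_1,b_0]<0$ and $\langle f\rangle_J>\bar f$, while $k=\langle v\rangle_J$ is as close to $\bar v$ as we wish. We include $b_0$, $b_1$ and $k$ in $\Gamma$.

Let $y_0$ be a maximum point of $G(0,x)-kx$. If $y_0=1$, put $\tau_1=0$. Otherwise, we insert at $y_0$ one unsplit front with $u^-=b_0$ and $u^+=b_1$. It moves to the right and reaches $x=1$ at a time $\tau_1$. We set
\[
F_1=\max(\rho_1,\rho_*)\ \text{ for }\tau<\tau_1,\qquad F_1=\rho_0\ \text{ for }\tau\ge\tau_1 .
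\]
The jumps created on the two sides of the inserted front are resolved as in Step 1. Since $\bar u(y_0-)\ge k\ge\bar u(y_0+)$, the resulting fronts move away from it, by convexity of $f$. If $y_0=0$, the same is true of the steps emitted from the boundary.

We check that the inserted front meets no other front before $\tau_1$. Along it, $G-kx$ grows at a constant rate $r$, equal to the value at $k$ of the chord of $f$ over $J$. Hence
\[
r>\langle f\rangle_J\ge\max(f(k),\bar f).
\]
The rates in \eqref{Mk} are all smaller than $r$. Indeed, at a maximum point $0$ we have $\rho_*\le u_0\le k$, so $j_0\le f(k)$. At a maximum point $1$, either $k\le u_1\le\rho_*$ and $j_1\le f(k)$, or $u_1=\rho_1>\rho_*$ and $j_1\le\bar f$. So the inserted front remains a maximum point of $G-kx$ up to its first collision.

A front catching up with it from the left must be an ascent from a state below $b_1$. Since two neighboring steps never meet, the state to the left of the collision point is then at most $b_1<k$, even if several fronts arrive together. This contradicts maximality. In the same way, a collision from the right would produce a right state at least $b_0>k$, which is also impossible.

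For $\tau<\tau_1$, formula \eqref{jump} gives $D_*=\Lambda(r-\langle f\rangle_J)$ and, by admissibility, $D_1=0$. In this period $R_k$ has derivative $r-j_1$, and it vanishes at $\tau_1$. Therefore
\[
\int_0^{\tau_1}(D_*-B_1)\,d\tau\le\Lambda\int_0^{\tau_1}(r-j_1)\,d\tau=-\Lambda R_k(\bar u).
\]
For $\tau>\tau_1$ there are two possibilities. If $u_1=\rho_0$, then $D_1=B_1$. If $u_1\le\hat\rho_0\le\rho_1$, then $D_1=0\le B_1$. So \eqref{cost} is at most $S_{\rb}(\bar u)-\Lambda R_k(\bar u)+C\mathfrak m$. In view of \eqref{shock2}, it remains to take $k$ close to $\bar v$, and then $\mathfrak m$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{low}]
We first show that
\begin{equation}\label{conc}
\lim_{\e\to0}\e\log\mu_\e(B(\rb,\eta))=0\qquad\text{for every }\eta>0 .
\end{equation}
By Proposition \ref{up} below, whose proof does not use this subsection, $\mu_\e$ concentrates near $\{V=0\}$. This gives \eqref{conc} off the coexistence line.

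On that line, cover $\{V=0\}$ by finitely many balls $B(p_y,\eta/3)$ with $y\in(0,1)$. Their union has mass tending to one. Starting from $p_y$, let a shock with states $(\rho_0+\alpha,\rho_0)$ enter from $x=0$. It merges with the standing shock, and the resulting shock leaves through $x=1$ within a time $C/\alpha$. Only the left boundary contributes to the action, at rate at most $C\alpha^2$. We thus have a polygonal path from $p_y$ to the constant $\rho_0+\alpha$, with action at most $C\alpha$. Proposition \ref{pathlow} and the invariance of $\mu_\e$ now give \eqref{conc}, upon letting $\alpha\to0$.

Now let $V(u)<\infty$. Average $u$ over the cells of a fine partition, and take a convex combination with $\rb$, giving $\rb$ a small weight. Neither operation increases $S_{\rb}$. So, for any $\gamma>0$, there is a piecewise constant $\bar u\in B(u,\eta/3)$, with values in $(0,1)$, such that $V(\bar u)\le V(u)+\gamma$. Let $T$ be the duration of the path given by Lemma \ref{path}. By invariance,
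\[
\mu_\e(B(u,\eta))\ge\mu_\e(B(\rb,\eta/3))\inf_{\zeta\in B(\rb,\eta/3)}\P\big(d(u_\e^\zeta(T),\bar u)\le2\eta/3\big).
\]
The result follows from \eqref{conc} and Proposition \ref{pathlow}, since $\gamma$ is arbitrary.
\end{proof}

\subsection{Upper bound}

\begin{proposition}\label{up}
For every closed set $\mathcal F\subset U$, we have $\limsup_{\e\to0}\e\log\mu_\e(\mathcal F)\le-\inf_{\mathcal F}V$.
\end{proposition}

We need two deterministic lemmas. Let $\beta_n\in C_c^\infty(0,1)$ be nonnegative and increase to $1$. We assume that $\beta_n=1$ on an interval containing $\rho_0$, $\rho_1$ and, in case (C), $K'$. Let $V_n$ be obtained from \eqref{fan} or \eqref{shock2} by replacing $s''$ with $\beta_ns''$ in $S_{\rb}$. Then $V_n$ is lower semicontinuous on $U$ and continuous in $L^1$, and $V_n\uparrow V$.

The treatment of case (C) in the first lemma is related to the method of relative entropy with a shift \cite{Le}.

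\begin{lemma}\label{lyap}
If $I_T(u)<\infty$, then $V_n(u(t_2))\le V_n(u(t_1))+I_T(u)$ for a.e.\ $t_1<t_2$.
\end{lemma}

\begin{proof}
By \eqref{bal}, it suffices to show that $\frac d{dt}(V-S_{\rb})+B_0+B_1$ is bounded by the dissipation rate at the levels $v$ where $\beta_n=1$. The functions $M_k(t)=\max_x(h(t,x)-kx)$ are Lipschitz.

{\em Cases (A) and (B).} Fix $v\in(\rb,\rho_1)$, and let $k=\hat v<\rho_*$. The density of $m_u^-$ at $x=1$ is $\1_{u_1\le v}(f(v)-j_1)^+$. We claim that, for a.e.\ $t$,
\begin{equation}\label{level}
\frac d{dt}R_k+f(v)-j_1\le\1_{u_1\le v}(f(v)-j_1)^+ .
\end{equation}
Where $R_k=0$, its derivative vanishes a.e., and \eqref{level} holds because $u_1>v$ implies $j_1>f(v)$.

Where $R_k>0$, the maximum $M_k$ is attained at some $y<1$. By convexity, $z=h-kx+f(k)t$ satisfies $z_t+f'(k)z_x\le0$, and $f'(k)<0$. Hence $z(t,y)\le z(t-r,y+|f'(k)|r)$ for small $r>0$. It follows that $M_k'\le-f(k)=-f(v)$. By \eqref{LR}, the left side of \eqref{level} is then nonpositive.

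We integrate \eqref{level} against $s''(v)\,dv\,dt$. The levels $v\in(\rho_0,\rb)$ are treated symmetrically, using $L_{\hat v}$ and the dissipation at $x=0$.

{\em Case (C).} Write $M=M_{\bar v}$. By \eqref{LR} and \eqref{shock2}, we must prove that $\Lambda(-M'-\bar f)$ is at most the dissipation rate at the levels in $K\cup K'$. By Jensen's inequality on $K'$, we have $f(\bar v)\le\bar f$.

For a.e.\ $t$, the functions $M$, $h(\cdot,0)$ and $h(\cdot,1)$ are differentiable at $t$, and the time slice avoids the exceptional $\mathcal H^1$-null set of Theorem \ref{struct}. Let $y$ be a maximum point at such a time. There are four possibilities.

(a) The point $y$ is interior, and some blow-up of $u$ at $(t,y)$ is constant. By maximality, the constant is $\bar v$. Comparing $M$ with $h(\cdot,y)-\bar vy$, we get $-M'\le f(\bar v)\le\bar f$, and there is nothing to prove.

(b) The point $y$ lies on a front. By maximality, $u^-\ge\bar v\ge u^+$. Comparing $M$ with the values of $h-\bar vx$ along the tangent line, we get $-M'\le c\bar v-\ell$. Hence
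\[
\Lambda(-M'-\bar f)\le\int_{K'}(cv-\ell-f(v))\,s''\,dv\le\int_{K'}\psi^+s''\,dv .
\]
By \eqref{jump}, the last integral is the dissipation rate of this front at the levels in $K'$.

(c) We have $y=0$. Then $-M'\le j_0$. Moreover $u_0\le\bar v$ for a.e.\ such $t$, since $(h(t,r)-h(t,0))/r\to u_0(t)$ in $L^1(0,T)$. We may assume that $j_0>\bar f$. As $\bar f\ge f(\bar v)$, this forces $u_0<\rho_*$. For $v\in K$, the density of $m_u^-$ at $x=0$ is $\1_{v\ge u_0}(j_0-f(v))^+$. This is at least $j_0-f(v)$, because $v<u_0$ implies $f(v)>j_0$. Integrating over $K$, we find that the dissipation rate is at least $\Lambda(j_0-\bar f)$.

(d) We have $y=1$. Then $-M'\le j_1$ and $u_1\ge\bar v$. If $j_1>\bar f$, then $u_1>\rho_*$. For $v\in K$, the density of $m_u^-$ at $x=1$ is $\1_{v<u_1}(j_1-f(v))^+\ge j_1-f(v)$, and we conclude as in (c).
\end{proof}

\begin{lemma}\label{relax}
Let $u$ be a weak solution on $(-\infty,0]$ with finite total action. Then there are $t_k\to-\infty$ and $u_\infty\in U$, with $V(u_\infty)=0$, such that $u(t_k+\cdot)\to u_\infty$ in $L^1((0,1)^2)$.
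\end{lemma}

\begin{proof}
By compactness of the level sets of the action, the translates $u(t+\cdot)$ have limit points as $t\to-\infty$. These are weak solutions on $\R$ with zero action. The set of limit points is closed and invariant under time translations. Let $\tilde u$ be one of them, so that $m_{\tilde u}\le0$. Using the weights $1-x$ and $x$ in \eqref{m}, we obtain, in the sense of distributions,
\begin{align}
\frac d{dt}\int(1-x)(\tilde u-v)^+\,dx&\le-\int\1_{\tilde u>v}(f(\tilde u)-f(v))\,dx,&&v\ge\rho_0,\label{k1}\\
\frac d{dt}\int x\,(v-\tilde u)^+\,dx&\le-\int\1_{\tilde u<v}(f(\tilde u)-f(v))\,dx,&&v\le\rho_1,\label{k2}\\
\frac d{dt}\int(1-x)(v-\tilde u)^+\,dx&\le-\int\1_{\tilde u<v}(f(v)-f(\tilde u))\,dx,&&v\le\rho_0 .\label{k3}
\end{align}
A bounded nonnegative function $Y$ on $\R$ with $Y'\le-cY$, $c>0$, must vanish. We apply this to \eqref{k1} with $v>\max(\rho_0,\rho_*)$, and to \eqref{k2} with $v<\min(\rho_1,\rho_*)$. It follows that
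\[
\min(\rho_1,\rho_*)\le\tilde u\le\max(\rho_0,\rho_*).
\]
In case (A), this means that $\tilde u=\rb$. In cases (B) and (C), off the coexistence line, we have $f(\rho_0)-f(r)\ge c(\rho_0-r)$ for $r$ in the above range. So \eqref{k3} with $v=\rho_0$ gives $\tilde u=\rb$.

On the coexistence line, \eqref{k3} shows that the nonnegative function $f(\rho_0)-f(\tilde u)$ is integrable on $\R\times(0,1)$. Passing to a limit of translates of $\tilde u$, we may assume that $\tilde u$ takes only the values $\rho_0$ and $\rho_1$. Then $f(\tilde u)$ is constant, so $\tilde u$ does not depend on time. For $v\in K$, the inequality $m_{\tilde u}\le0$ now says that $\1_{\tilde u>v}$ is nonincreasing in $x$. Hence $\tilde u=p_y$ for some $y$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{up}]
By invariance, $\mu_\e(\mathcal F)\le\sup_{\zeta\in U}\P(u_\e^\zeta(T)\in\mathcal F)$ for every $T>0$. So Proposition \ref{pathup} gives
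\[
\limsup_{\e\to0}\e\log\mu_\e(\mathcal F)\le-r,\qquad r:=\sup_{T>0}\ \inf\{I_T(u):\ u(T)\in\mathcal F\}.
\]
We may assume that $r<\infty$. By compactness of the level sets and a diagonal argument, there is a weak solution $u$ on $(-\infty,0]$ with $u(0)\in\mathcal F$ and total action at most $r$.

Fix $n$. By Lemma \ref{relax}, we can choose times $t_k'\to-\infty$, outside the exceptional set of Lemma \ref{lyap}, such that $u(t_k')\to u_\infty$ in $L^1$. Lemma \ref{lyap} then gives
\[
V_n(u(t))\le V_n(u_\infty)+r\le r\qquad\text{for a.e. }t<0 .
\]
By lower semicontinuity, $V_n(u(0))\le r$. Letting $n\to\infty$, we obtain $\inf_{\mathcal F}V\le V(u(0))\le r$.
\end{proof}

Propositions \ref{low} and \ref{up} together prove Theorem \ref{main}.

\end{document}
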